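# Degrees of roughness for finitely generated groups of sphere homeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** A countable group acting on the circle can always be made bi-Lipschitz. We show that on every sphere of dimension at least two there are finitely generated groups of homeomorphisms with no faithful bi-Lipschitz action. An exponent measuring this failure takes every value in $[0,1]$. On the 2-sphere, no modulus of continuity accommodates all finitely generated groups.

## 1. Introduction

The usual measure of how well an abstract group can act on a manifold is its *critical regularity*, the supremum of the $\alpha$ for which it has a faithful $C^\alpha$ action. Kim and Koberda [11] showed that every $\alpha\ge1$ occurs for finitely generated groups on the interval and the circle, and Mann and Wolff [14] gave another approach. Escayola and Nyberg-Brodda [7] recently obtained the same range on spheres and real projective spaces, using higher-rank lattices. These results concern differentiable actions. Here we look at the range between continuity and the Lipschitz condition.

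In dimension one this range is invisible. By a theorem of Deroin, Kleptsyn and Navas [6], every countable group of circle homeomorphisms is conjugate to a group of bi-Lipschitz maps. In higher dimensions there are obstructions to improving even a single map by conjugation, such as Harrison's examples [10] and infinite topological entropy. These say nothing about the abstract group, which may have quite different actions. The question is whether an *algebraic* obstruction exists: must a finitely generated group of homeomorphisms of a compact manifold be isomorphic to a group of bi-Lipschitz homeomorphisms of that manifold? (See Navas [15] for this circle of problems.) We show that the answer is no.

Our method comes from ring theory. Hannah and O'Meara [9] grade infinite matrices by how far they move the $n$th basis vector. They then build algebras in which short products reach so many matrix positions that no narrower representation has room for them. We replace the index $n$ by the logarithmic distance between two points. For distinct $x,y$ in the unit sphere $S^d\subset\mathbf R^{d+1}$, define their *scale* to be
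$$\ell(x,y)=1+\log\frac{2}{|x-y|}\ \ge 1 .$$
A function $\kappa$ is a *growth curve* for a homeomorphism $f$ if
$$\ell(fx,fy)\le n+\kappa(n)\quad\text{and}\quad \ell(f^{-1}x,f^{-1}y)\le n+\kappa(n),\qquad\text{where } n=\ell(x,y),$$
for all $x\neq y$. If some constant multiple of $\kappa$ is a growth curve, we say that $f$ has $O(\kappa(n))$ *growth*.

## 2. Statement of main results

Throughout, $d\geq2$. The maps of $O(1)$ growth are exactly the bi-Lipschitz maps. Our first theorem says that any relaxation of this condition, however slight, produces new groups.

**Theorem 1.** *Let $\kappa:[1,\infty)\to[1,\infty)$ be nondecreasing and unbounded. There is a group generated by finitely many homeomorphisms of $S^d$ of $O(\kappa(n))$ growth that has no faithful action on $S^d$ by bi-Lipschitz homeomorphisms.*

The proof has two ingredients. One is a rigidity statement for continuous actions, the Proposition below. The other is the construction of [9], which we transfer from matrix positions to the coordinates of a Cantor set. That construction also measures how far a group is from being Lipschitz. For $r\in[0,1]$ put
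$$H(r)=\{f\in \operatorname{Homeo}(S^d)\mid f\text{ has }O(n^r)\text{ growth}\}.$$
Since $n+cn^r\le(1+c)n$ for $n\geq1$, these sets are groups. They increase from the bi-Lipschitz group $H(0)$ to the bi-Hölder group $H(1)$.

**Definition.** The *bandwidth* of a group $G$ on $S^d$ is
$$\inf\{r\in[0,1]\mid G\text{ embeds in }H(r)\},$$
or $\infty$ if there is no such $r$.

**Theorem 2.** *For every $r\in[0,1]$ there is a finitely generated subgroup of $H(r)$ whose bandwidth on $S^d$ is exactly $r$.*

For countable-dimensional algebras, linear growth is always attainable [9, Theorem 1]. For groups acting on the 2-sphere there is no such ceiling.

**Theorem 3.** *Let $\omega:[0,\infty)\to[0,\infty)$ be continuous and increasing, with $\omega(0)=0$. There is a finitely generated subgroup of $\operatorname{Homeo}(S^2)$ with no faithful action on $S^2$ in which every element has modulus of continuity $O(\omega)$.*

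Taking $\omega(t)=1/\log(e+1/t)$ gives a group of bandwidth $\infty$. Since quasiconformal maps are Hölder, this group has no faithful quasiconformal action on $S^2$ either.

All three theorems depend on the following result, which assumes no regularity of the action.

**Proposition.** *There is a finitely generated group $\Gamma$ of smooth diffeomorphisms of $S^d$ with the following property. Let $\Gamma\le G\le\operatorname{Homeo}(S^d)$, and let $\rho:G\to\operatorname{Homeo}(S^d)$ be any injective homomorphism. Then there are a compact $\rho(G)$-invariant set $Y$ and a continuous surjection $\varphi:Y\to S^d$ such that*
$$\varphi(\rho(g)y)=g\,\varphi(y)\qquad(g\in G,\ y\in Y).$$

In particular, the topological entropy of $\rho(g)$ is at least that of $g$. Lipschitz maps of $S^d$ have finite entropy, whereas a generic homeomorphism has infinite entropy [17]. So for generic $f$ the group $\langle\Gamma,f\rangle$ has no faithful bi-Lipschitz action on $S^d$.

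The proof of the Proposition combines familiar devices. Smith theory is applied to actions of discrete groups on spheres in [3], centralizers of torsion elements are used to find fixed points in [5], and the recovery of points from subgroups with small support is central to Rubin's work [16]. Our use of torsion is the reason for working on spheres. We do not settle the corresponding questions for general manifolds, or Theorem 3 for $d>2$.

## 3. Proof of the Proposition

Write $S$ for the sphere carrying the given action of $G$, and $X$ for the copy on which $\rho$ acts. For $A\le G$, let $\operatorname{Fix}(A)\subseteq X$ be the fixed set of $\rho(A)$. For an open set $V\subseteq S$, let $G_V$ consist of the elements of $G$ whose closed support lies in $V$, and let $G_V'$ be its commutator subgroup.

Let $E\cong(\mathbf Z/2)^{d+1}$ be the group of diagonal matrices with entries $\pm1$, and let $E^+=E\cap SO(d+1)$. Fix disjoint closed round discs $D_0,D_1\subset S$. We take $\Gamma$ to be generated by three finite families:

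* **(a)** the signed permutation matrices and, if $d=2$, a rotation $c$ of order 12;
* **(b)** generators of a dense subgroup of the identity component of the Möbius group of $S$;
* **(c)** finite sets $T_0,T_1$ of smooth diffeomorphisms, with $T_i$ supported in $S\setminus D_i$, such that the commutator subgroups of $\langle T_0\rangle$ and $\langle T_1\rangle$ together generate a group containing $E^+$.

Family (b) exists because every connected Lie group has a finitely generated dense subgroup. For (c) we use two standard facts (see [1]). By the fragmentation lemma, a smooth diffeomorphism isotopic to the identity is a product of elements of the groups $\operatorname{Diff}^\infty_c(S\setminus D_i)_0$. By Thurston's theorem, these groups are perfect. Apply this to the finitely many elements of $E^+$.

**Step 1.** *$\operatorname{Fix}(E^+)$ is empty. Moreover, some finite group $F\le\Gamma\cap O(d+1)$ has subgroups $A_1,A_2$ with $A_1\cap A_2=1$ such that $\operatorname{Fix}(A_1)=\operatorname{Fix}(A_2)$ consists of two points.*

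We use Smith theory in the following form [2, Chapters IV, V, XIII]. For $A\le E$, the set $\operatorname{Fix}(A)$ is a compact mod 2 cohomology manifold with the mod 2 cohomology of a sphere. Its dimension $n(A)$ does not increase when $A$ is enlarged. The set is empty if $n(A)=-1$, has two points if $n(A)=0$, and is all of $X$ if $n(A)=d$. Borel's formula, applied to $E/A$ acting on $\operatorname{Fix}(A)$, gives
$$n(A)-n(E)=\sum_B\,\bigl(n(B)-n(E)\bigr),$$
where $B$ runs over the subgroups of index 2 in $E$ that contain $A$.

For a nontrivial character $\chi:E\to\{\pm1\}$ put $m(\chi)=n(\ker\chi)-n(E)$, and put $m(1)=n(E)+1$. These are nonnegative integers, and
$$n(A)+1=\sum_{\chi|_A=1}m(\chi).\tag{1}$$
Taking $A=1$ shows that they sum to $d+1$. Since $\rho$ is injective, $n(A)<d$ whenever $A\neq1$. Hence the characters with $m(\chi)>0$ have trivial common kernel. They therefore form a basis $\chi_0,\dots,\chi_d$ of the character group, and each has $m(\chi_i)=1$.

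The permutation matrices normalize $E$, so they permute this basis. Characters of $E$ correspond to subsets of the $d+1$ coordinates, and every orbit other than $\{1\}$ and $\{\det\}$ has at least $d+1$ members. If $\det$ belonged to the basis, the other $d$ members could not form an invariant set. Thus $m(1)=m(\det)=0$, and (1) gives $\operatorname{Fix}(E^+)=\varnothing$.

Suppose $d\ge3$. Take $F=E$ and $A_0=\ker\chi_0$. Let $A_1\le A_0$ be generated by the element on which $\chi_1,\dots,\chi_d$ all equal $-1$, and let $A_2=A_0\cap\ker(\chi_1\chi_2\chi_3)$. Then $A_1\cap A_2=1$. On each of $A_0,A_1,A_2$, the only trivial basis character is $\chi_0$. By (1), all three fixed sets have two points. They coincide, since $\operatorname{Fix}(A_0)$ is contained in the other two.

Suppose $d=2$. By Kerékjártó's theorem (see [12]), a finite group of homeomorphisms of $S^2$ is topologically conjugate to a subgroup of $O(3)$. The map $\rho(c^2)$ preserves orientation and has order 6, so it is conjugate to a rotation. Take $F=\langle c\rangle$, $A_1=\langle c^4\rangle$ and $A_2=\langle c^6\rangle$.

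**Step 2.** *If $V\subseteq S$ is open and not dense, then $\operatorname{Fix}(G_V')\neq\varnothing$.*

Let $P$ be the pair of points from Step 1. Choose an open disc $U\subset S$ whose translates under $F$ are pairwise disjoint. For $h\in G_U$ and $i=1,2$ put
$$h^{(i)}=\prod_{a\in A_i}aha^{-1}\in G .$$
The factors have disjoint supports, so $h^{(i)}$ commutes with $A_i$. Hence $\rho(h^{(i)})$ permutes $P$.

Let $g,h\in G_U$. Since $A_1\cap A_2=1$, the only translate of $U$ on which both $g^{(1)}$ and $h^{(2)}$ can be nontrivial is $U$ itself. Therefore
$$[g^{(1)},h^{(2)}]=[g,h].$$
Any two permutations of $P$ commute, so $\rho(G_U')$ fixes $P$ pointwise.

Now $\overline V$ is a proper compact subset of $S$, so some orientation-preserving Möbius transformation maps it into $U$. This is an open condition, so by (b) it is satisfied by some $u\in\Gamma$. Then $uG_V'u^{-1}\le G_U'$, and $\rho(G_V')$ fixes $\rho(u)^{-1}P$.

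**Step 3.** *Construction of $\varphi$.*

For $p\in S$ put
$$Y_p=\bigcap\{\operatorname{Fix}(G_V')\mid V\text{ open},\ p\notin\overline V\}.$$
The sets $V$ occurring here are closed under finite unions. Step 2 and compactness therefore give $Y_p\ne\varnothing$. Also $\rho(g)Y_p=Y_{gp}$ for all $g\in G$.

If $p$ and $q$ are interior points of $D_0$ and $D_1$ respectively, then (c) gives $Y_p\cap Y_q\subseteq\operatorname{Fix}(E^+)=\varnothing$. The orientation-preserving Möbius group is 2-transitive, so by (b) every pair of distinct points can be moved into this position by $\Gamma$. Hence the sets $Y_p$ are pairwise disjoint.

Let $Y=\bigcup_pY_p$, and let $\varphi$ take the value $p$ on $Y_p$. The set $\{(y,p)\mid y\in Y_p\}$ is closed in $X\times S$, since its complement is the union of the open sets
$$\bigl(X\setminus\operatorname{Fix}(G_V')\bigr)\times\bigl(S\setminus\overline V\bigr).$$
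Thus $Y$ is compact and $\varphi$ is continuous. It is onto and equivariant by construction. ∎

## 4. Proof of Theorems 1 and 2

We first turn permutations of $\mathbf N=\{1,2,\dots\}$ into homeomorphisms. Below, $C$ and $c$ denote positive constants that may change from line to line.

Identify $Q=[-1,1]^d$ with a subset of $S$ by stereographic projection. The Euclidean and spherical distances are comparable on $Q$. Put $\lambda=1/16$ and
$$\theta_0(x)=\lambda x-\tfrac14e_1,\qquad \theta_1(x)=\lambda x+\tfrac14e_1 .$$
For a binary word $v=v_1\cdots v_n$, call $Q_v=\theta_{v_1}\cdots\theta_{v_n}Q$ a cube of *depth* $n$. It has half-side $\lambda^n$ and centre $a_ve_1$ for some real $a_v$. For fixed $n\ge1$ these cubes lie in $\frac13Q$, and the intervals $I_v=[a_v-\lambda^n,a_v+\lambda^n]$ are at least $\lambda^n$ apart.

The cubes define a Cantor set $K$, which we identify with $\{0,1\}^{\mathbf N}$. A permutation $\pi$ of $\mathbf N$ acts on $K$ by moving the entry in position $j$ to position $\pi(j)$.

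**Lemma.** *Suppose $\pi$ preserves each member of a partition of $\mathbf N$ into consecutive intervals of lengths $b_1,b_2,\dots$. Put $M_k=b_1+\dots+b_k$ and $M_0=0$. Then the action of $\pi$ on $K$ extends to a homeomorphism $f=f_\pi$ of $S$ such that, for each pair $x\ne y$, some $k\ge0$ satisfies*
$$|\ell(fx,fy)-\ell(x,y)|\le Cb_{k+1},\qquad \min\{\ell(x,y),\ell(fx,fy)\}\ge c(M_k+1).\tag{2}$$

*Proof.* We begin with a single permutation $v\mapsto v'$ of the binary words of length $n\geq1$. We claim that some homeomorphism supported in $\frac12Q$ translates each $Q_v$ onto $Q_{v'}$ and has bi-Lipschitz constant at most $C^n$.

Let $\psi_t$ be the flow of a smooth vector field on $\mathbf R$ that is supported in $(-\frac12,\frac12)$ and equals 1 on $[-\frac13,\frac13]$. Let $\eta:\mathbf R^{d-1}\to[0,1]$ be smooth, supported in $(-\frac12,\frac12)^{d-1}$, and equal to 1 on $[-\frac13,\frac13]^{d-1}$. Given $\{i,j\}=\{1,2\}$ and a Lipschitz function $h:\mathbf R\to[-1,1]$, consider the shear that changes only the $i$th coordinate, by
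$$x_i\mapsto\psi_{\eta(\hat x_i)h(x_j)}(x_i).$$
Here $\hat x_i$ lists the coordinates other than $x_i$. The inverse shear is obtained by replacing $h$ with $-h$, and both have Lipschitz constant at most $C(1+\operatorname{Lip}h)$.

Apply three such shears in turn:

1. $i=2$, with $h=a_v$ on $I_v$;
2. $i=1$, with $h=a_{v'}-a_v$ on $I_v$;
3. $i=2$, with $h=-a_v$ on $I_{v'}$.

In each case interpolate $h$ linearly between the intervals and keep it constant beyond them, so that $\operatorname{Lip}h\le C\lambda^{-n}$. The cube $Q_v$ stays in $\frac13Q$ and is translated at each stage. Its centre follows the route
$$a_ve_1\ \to\ a_ve_1+a_ve_2\ \to\ a_{v'}e_1+a_ve_2\ \to\ a_{v'}e_1 .$$
This proves the claim. It is the place where the construction needs $d\geq2$.

Let $g_k$ be the map given by the claim for the action of $\pi$ on the $k$th interval. Let $\tilde g_k$ act as the rescaled copy of $g_k$ in every cube of depth $M_{k-1}$, and as the identity elsewhere. Put $F_k=\tilde g_1\cdots\tilde g_k$. By induction, $F_k$ permutes the cubes of depth $M_k$ by translations, as prescribed by $\pi$. All later factors are supported in the concentric half-size copies of these cubes.

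It follows that $F_k$ and $F_k^{-1}$ converge uniformly. The limit $f$ is a homeomorphism inducing $\pi$ on $K$. The $\tilde g_k$ commute with one another, since each permutes by translations the cubes in which the later ones act identically. So $f^{-1}$ arises from the $g_k^{-1}$ by the same construction.

If $x,y$ are not both in $Q$, then either both are fixed or their distance is bounded below before and after applying $f$. In this case (2) holds with $k=0$.

Otherwise, let $k$ be the largest index for which $x,y$ lie in a common cube of depth $M_k$. The pair $fx,fy$ gives the same $k$, and the second inequality of (2) follows. On the common cube, $F_{k+1}$ has Lipschitz constant at most $C^{b_{k+1}}$.

If $fx\ne F_{k+1}x$, then $x$ lies in the half-size copy of a cube of depth $M_{k+1}$, and $y$ lies outside that cube. Hence, in Euclidean distance,
$$|fx-F_{k+1}x|\le2\sqrt d\,\lambda^{M_{k+1}}\le4\sqrt d\,|x-y| .$$
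The same holds with $x$ and $y$ exchanged. Thus
$$|fx-fy|\le(C^{b_{k+1}}+8\sqrt d)\,|x-y|.$$
Applying this to $f^{-1}$ as well gives the first inequality of (2). ∎

We now choose the permutations, following the pattern of blocks, shifts and binary search in [9]. Let $n_1,n_2,\dots$ be odd integers, each at least 3, with $\log n_k=O(k)$. Divide $\mathbf N$ into consecutive blocks $J_k$ of length $n_k$, and put $N_k=n_1+\dots+n_k$ and $N_0=0$. Label the positions in $J_k$, in order, by $0,1,\dots,n_k-1\in\mathbf Z/n_k$.

Let $\alpha$ add 1 in every block, and let $\beta$ multiply by 2 in every block. Let $\gamma$ exchange the last position of $J_k$ with the first position of $J_{k+1}$ for every $k$. Apply the Lemma to $\alpha$ and $\beta$ with the blocks $J_k$, and to $\gamma$ with intervals of length at most 2. In particular, $f_\gamma$ is bi-Lipschitz. Our group is
$$G=\langle\Gamma,f_\alpha,f_\beta,f_\gamma\rangle .$$

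**Key Property.** *For each $j\le N_k$ there is a product $w_j$ of at most $Ck$ of the maps $f_\alpha^{\pm1},f_\beta^{\pm1},f_\gamma^{\pm1}$ such that the first entry of $w_jp$ is the $j$th entry of $p$, for all $p\in K$.*

Indeed, suppose $j\in J_i$ with $i\le k$. By binary expansion, the label of $j$ is obtained from the label 0 by $O(\log n_i)$ applications of $\alpha$ and $\beta$. Reversing these moves takes $j$ to the first position of $J_i$. Each application of $\alpha\gamma$ then takes the first position of a block to the first position of the preceding block, until position 1 is reached.

Now suppose that $\rho:G\to H(s)$ is injective, for some $0\le s<1$. Three steps show that this limits the growth of $N_k$. The first is the analogue of Step 1 in [9].

**Step 1.** *If $w$ is a product of $m$ homeomorphisms with growth curve $cn^s$, then*
$$\ell(x,y)^{1-s}\le\ell(wx,wy)^{1-s}+cm .$$

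By concavity, $(n+cn^s)^{1-s}\le n^{1-s}+c$. Apply this successively to the $m$ factors of $w^{-1}$.

**Step 2.** *For each $k$, the sphere $X$ contains $2^{N_k}$ distinct points, any two of which have scale at most $Ck^{1/(1-s)}$.*

Take $\varphi:Y\to S$ from the Proposition. The sets $Z_i=\varphi^{-1}(Q_i)$, for $i=0,1$, are compact and disjoint. So the scales of pairs in $Z_0\times Z_1$ are bounded by a constant $\ell_0$.

For each binary word $v$ of length $N_k$, choose $y_v\in Y$ with $\varphi(y_v)\in K\cap Q_v$. Suppose $v$ and $v'$ differ in position $j$. By the Key Property and equivariance, $\rho(w_j)$ sends one of $y_v,y_{v'}$ into $Z_0$ and the other into $Z_1$. The images of the three generators have a common growth curve $cn^s$. Step 1 therefore gives
$$\ell(y_v,y_{v'})^{1-s}\le\ell_0^{1-s}+Ck .$$

**Step 3.** $N_k=O(k^{1/(1-s)})$.

A subset of $S^d$ whose pairs all have scale at most $n$ contains at most $e^{Cn}$ points. Apply this to the points of Step 2 and take logarithms.

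It remains to choose the block lengths.

For Theorem 1, let $n_k$ be the largest odd integer not exceeding $\min\{2k+1,\,3\kappa(\sqrt k)\}$. For large $k$ we have $c(N_k+1)\ge\sqrt{k+1}$, so (2) shows that the generators of $G$ have $O(\kappa(n))$ growth. Since $n_k\to\infty$, we have $N_k/k\to\infty$. Step 3 with $s=0$ excludes an embedding in $H(0)$.

For Theorem 2, the case $r=0$ is supplied by $\Gamma$. If $0<r<1$, put
$$n_k=2\lceil k^{r/(1-r)}\rceil+1,$$
so that $N_k$ is comparable to $k^{1/(1-r)}$. If $r=1$, put $n_k=2^k+1$, so that $N_k\ge2^k$. In both cases $n_{k+1}\le C(N_k+1)^r$, and (2) gives $G\le H(r)$. In both cases Step 3 excludes an embedding in $H(s)$ for every $s<r$. ∎

## 5. Proof of Theorem 3

We again force too many points to lie far apart, this time along the orbit of a rotation. Besides Kerékjártó's theorem, we use three known results.

* **Strong distortion** (Calegari, Freedman and Cornulier [4]). There is a sequence of integers such that, given any sequence in $\operatorname{Homeo}(S^2)$, some finite set of homeomorphisms expresses its terms by words whose lengths are bounded by the corresponding integers.
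* **Rigidity of Thompson's group $T$** (Ghys; see [13]). Every nontrivial action of $T$ on the circle by homeomorphisms is semiconjugate to the standard one, up to orientation. In particular, it has the standard rotation numbers up to sign.
* **Brouwer's lemma** (see [8]). If $\tau$ is an orientation-preserving homeomorphism of the plane without fixed points, and an open disc $\Delta$ is disjoint from $\tau\Delta$, then $\Delta$ is disjoint from $\tau^i\Delta$ for all $i\neq0$.

By strong distortion, there are positive integers $m_k$ such that any sequence of pairs $(R_k,w_k)$ of homeomorphisms can be expressed, in a suitable finite set, by words of length at most $m_k$.

Enlarging $\omega$, assume $\omega(t)\ge t$. Let $\Omega_k$ be the $m_k$-fold iterate of the function $k\omega$. Choose $\varepsilon_k,\delta_k\in(0,1)$ with
$$\Omega_k(\varepsilon_k)<1/k,\qquad \delta_k+\Omega_k(\delta_k)<\varepsilon_k .$$
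Choose a power of two $q_k\ge4$ so large that $S^2$ does not contain $q_k$ points at mutual distances at least $\delta_k$.

Let $R_k$ be the rotation through $2\pi/q_k$ about the third coordinate axis, and fix a point $p$ on the equator. Choose a homeomorphism $w_k$ that sends $R_k^jp$ into $D_0$ for even $j$ and into $D_1$ for odd $j$. This is possible because $\operatorname{Homeo}(S^2)$ is transitive on ordered tuples of distinct points. Let $\Sigma$ be a finite symmetric set in which $R_k$ and $w_k$ have length at most $m_k$.

Let $T$ act on $S^2$ by its standard action on longitude, preserving latitude. This action contains every $R_k$ and commutes with the equatorial reflection $\sigma\in E$. Our group is the finitely generated group
$$G=\langle\Gamma,T,\Sigma\rangle .$$

Suppose $\rho$ is a faithful action of $G$ in which every element has modulus of continuity $O(\omega)$. Take $\varphi:Y\to S$ from the Proposition. Fix $k$ so large that every element of $\rho(\Sigma)$ has modulus $k\omega$, and the distance between $\varphi^{-1}(D_0)$ and $\varphi^{-1}(D_1)$ is at least $1/k$. Then both $R=\rho(R_k)$ and $\rho(w_k)$ have modulus $\Omega_k$.

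**Step 1.** *The map $R$ is topologically conjugate to a rotation through $\pm2\pi/q_k$.*

Return to the basis $\chi_0,\chi_1,\chi_2$ of Section 3. It is invariant under permutations of the coordinates and contains neither $1$ nor $\det$. The three products of pairs of coordinate characters are not a basis, so it consists of the coordinate characters themselves. By (1), $n(\langle\sigma\rangle)=1$. Hence $\rho(\sigma)$ is conjugate to a reflection, and its fixed set is a circle preserved by $\rho(T)$.

Since $T$ is perfect, $R$ preserves orientation. Conjugate the finite group $\langle R,\rho(\sigma)\rangle$ into $O(3)$. Then $R$ is a rotation of order $q_k\ge4$ commuting with a reflection, so its axis is perpendicular to the mirror. It therefore turns the mirror circle through its own angle. In particular, $T$ acts nontrivially on that circle. By the rigidity of $T$, the angle is $\pm2\pi/q_k$.

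**Step 2.** *Choose $y_0\in\varphi^{-1}(p)$ and put $y_j=R^jy_0$. The open disc $\Delta_j$ of radius $\delta_k$ about $y_j$ is disjoint from $R\Delta_j$.*

The map $\rho(w_k)$ sends one of $y_j,y_{j+1}$ into $\varphi^{-1}(D_0)$ and the other into $\varphi^{-1}(D_1)$. Since $\Omega_k(\varepsilon_k)<1/k$, we obtain $|y_j-y_{j+1}|>\varepsilon_k$. The set $R\Delta_j$ lies within $\Omega_k(\delta_k)$ of $y_{j+1}$, so the choice of $\delta_k$ gives the claim.

**Step 3.** *The points $y_0,\dots,y_{q_k-1}$ have mutual distances at least $\delta_k$.*

By Step 2, $\Delta_j$ avoids the two fixed points of $R$. Their complement is an annulus, whose universal cover is a plane. By Step 1, $R$ has a lift $\tau$ that is conjugate to a translation and for which $\tau^{q_k}$ generates the deck group.

A lift of $\Delta_j$ is disjoint from its image under $\tau$. By Brouwer's lemma, it is disjoint from its images under all nonzero powers of $\tau$. Projecting, we find that $\Delta_j\cap R^i\Delta_j=\varnothing$ whenever $q_k$ does not divide $i$. Thus $\Delta_j$ contains no other point of the orbit.

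Step 3 contradicts the choice of $q_k$. ∎
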